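# Every separable Banach space can be renormed to have the fixed point property

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every separable Banach space has an equivalent norm for which each nonexpansive self-map of a nonempty closed bounded convex set has a fixed point. This applies to $c_0$, $L_1[0,1]$, $C[0,1]$ and every separable $L_1$-predual. For a separable dual space the norm can be chosen to be a dual norm.

## 1. Introduction

A Banach space has the *fixed point property* (FPP) if every nonexpansive self-map of a nonempty closed bounded convex subset has a fixed point.

The usual obstructions to this property are subspaces that are isometric, or nearly isometric, to classical sequence spaces. For example, every infinite-dimensional separable $L_1$-predual contains $c_0$ isometrically, by a theorem of Zippin, and so fails the FPP. Casini, Miglierina and Piasecki [3] refine Zippin's theorem using the hyperplanes $W_\alpha$ of $c$. They deduce that an $\ell_1$-predual contains almost isometric copies of $c$ exactly when its dual lacks the stable weak\* FPP.

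Does any such obstruction survive an arbitrary change of norm? For the spaces $W_\alpha$, which are all isomorphic to $c_0$, this is the long-standing problem of whether $c_0$ can be renormed to have the FPP.

**Previous results.**

- Lin [10] renormed $\ell_1$ to have the FPP, giving the first nonreflexive example.
- Domínguez Benavides [5] proved that every reflexive space has an FPP renorming. A recent preprint [11] proves the FPP for every real reflexive space in its given norm.
- Domínguez Benavides, Japón and Lin [6] extend Lin's theorem to a class of spaces with boundedly complete projection schemes of asymptotically $\ell_1$ type. This class includes nonreflexive variable Lebesgue spaces.
- Hernández-Linares [8] renormed $L_1[0,1]$ to have the FPP for *affine* maps.
- Barroso [2] proves that every renorming of $c_0$ has the FPP for *weakly compact* convex sets.
- The spaces $\ell_\infty$, $\ell_1(\Gamma)$ and $c_0(\Gamma)$, with $\Gamma$ uncountable, have no FPP renorming; see Dowling, Lennard and Turett [7].

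We settle the renorming problem for all separable spaces, real or complex.

**Theorem.** *Every separable Banach space has an equivalent norm with the fixed point property. The distortion can be taken to be less than $10^5$.*

By [7], separability cannot be omitted.

**Corollary.**

1. *Every separable $L_1$-predual, in particular $c_0$ and $C[0,1]$, has an FPP renorming. So does $L_1[0,1]$.*
2. *If $Y^*$ is separable, then $Y$ has an equivalent norm whose dual norm has the FPP.*

The 2018 preprint [1] announced that no space containing $c_0$ has the FPP. Its Lemma 3.1 is false: for the coefficients $(1,-1,1)$, parts (i) and (ii) of that lemma give $2(1-\varepsilon)\le1$.

**Method.** We construct one explicit norm on a space with a basis. A map without fixed points produces an ultrafilter with exact asymptotic properties, which we call *balanced* (Section 4). The norm is so rigid that only the identity map admits a balanced ultrafilter (Section 5).

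Several ingredients have precedents. The weights $\gamma_k$ below come from Lin's norm [10], and sums over successive intervals are familiar from Schlumprecht's space [12]. Compositions of resolvents and convex combinations are also used in [2, 11]. The decomposition in Lemma 2 is in the spirit of Kalton and Randrianarivony [9]. No result from these papers is needed in the proof.

## 2. The norm

Let $X$ have a Schauder basis. After an equivalent renorming, the projection onto each interval $E\subset\mathbb N$, also denoted by $E$, is contractive. Let $P_n$ be the projection onto the first $n$ coordinates, and put $Q_n=I-P_n$ and $Q_0=I$.

Let $\overline X$ be the space of formal series $z$ with $\|z\|=\sup_n\|P_nz\|<\infty$. Its closed balls are compact for coordinatewise convergence. The seminorm
$$\delta(z)=\lim_n\|Q_nz\|$$
vanishes on $X$. A functional is *finite* if it is a finite linear combination of coordinate functionals.

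Fix the constants
$$L=10^4,\quad \Delta=6(L+1),\quad \Lambda=30\Delta^2,\quad M=20\Lambda,\quad \eta=\frac1{20\Delta},$$
and put
$$g(m)=m+L\sqrt m,\qquad \gamma_k=1-2^{-k-1},\qquad \varepsilon_j=2^{-3^j}.$$
Let $(f_j)_{j\geq1}$ list, each infinitely often, the finite functionals of norm at most one with rational coefficients (Gaussian rational in the complex case). On $\overline X$ define
$$\|z\|_m=\sup_{E_1<\dots<E_m}\sum_{i=1}^m\|E_iz\|,\qquad [z]=\sup_{k\ge0,\ m\ge1}\frac{\gamma_k\|Q_kz\|_m}{g(m)},$$
$$N(z)=M\sup_j\big((1-\varepsilon_j^3)[z]+\varepsilon_j|f_j(z)|\big),$$
where the $E_i$ are finite intervals. The sequence $\|z\|_m$ is nondecreasing. Deleting a smallest summand shows that $\|z\|_m/m$ is nonincreasing.

Each of these norms is a supremum of countably many seminorms that depend on finitely many coordinates. In particular, $N=\sup_i|\varphi_i|$ for some finite functionals $\varphi_i$. With $a_i=2^{-i}/M$, our norm is
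$$|||z|||=\sup_{i\ge1}\big((1-a_i)[z]+a_i|\varphi_i(z)|\big).\tag{1}$$
All these norms are coordinatewise lower semicontinuous, and
$$\tfrac3\Delta\|z\|\le[z]\le|||z|||\le2\|z\|,\qquad M[z]\le N(z)\le2M\|z\|.\tag{2}$$

### Families

A *family* $u$ is a bounded $\overline X$-valued function on a set carrying an ultrafilter. We write $\operatorname{Lim}$ for limits along the ultrafilter, and "almost all" refers to it. With several variables we use the product ultrafilter, that is, the iterated limit in which **the first variable is outermost**.

The *head* $Hu\in\overline X$ is the coordinatewise limit of $u$. The *tail seminorms* of $u$ are
$$\langle u\rangle_m=\lim_n\operatorname{Lim}\|Q_nu\|_m.$$
They do not change when a constant vector of $X$ is added to $u$.

**Lemma 1.** *Let $u$ be a family with head $h$.*

(a) $\operatorname{Lim}[u]=\sup_{k,m}\gamma_k\operatorname{Lim}\|Q_ku\|_m/g(m)$.

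(b) $\delta(h)\le[h]\le\operatorname{Lim}[u]$ *and* $\langle u\rangle_m\le g(m)\operatorname{Lim}[u]$.

(c) $\|h\|_i+\langle u\rangle_j\le\operatorname{Lim}\|u\|_{i+j}$, *and*
$$\operatorname{Lim}\|u\|_m\le\max_{\substack{i+j=m+1\\ i,j\ge1}}\big(\|h\|_i+\langle u\rangle_j\big)\le m\|h\|+\langle u\rangle_m.$$

(d) *If $\|h\|\le b$ and $\langle u\rangle_j\le bj+c_j$ for all $j$, with $(c_j)$ nondecreasing, then* $\operatorname{Lim}\|u\|_m\le\|h\|+bm+c_m$.

(e) $\operatorname{Lim}|||u|||\le\max(\operatorname{Lim}[u],N(h))$.

(f) *If $\operatorname{Lim}|||u|||\le\rho\le\operatorname{Lim}[u]$, then $N(h)\le\rho$.*

*Proof.* Restricting the supremum in $[\cdot]$ to $k\le k_1$ loses at most a factor $\gamma_{k_1}$. Restricting it to $m\le m_1$ loses at most a factor $m_1/g(m_1)$. Both factors tend to one, so each of the two suprema commutes with ultrafilter limits. This gives (a).

Part (b) follows from (a), lower semicontinuity and the inequality $\|Q_kh\|_m\ge m\delta(h)$.

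Among successive intervals, at most one contains both $n$ and $n+1$. Hence
$$\|P_nu\|_i+\|Q_nu\|_j\le\|u\|_{i+j},\qquad \|u\|_m\le\max_{\substack{i+j=m+1\\ i,j\ge1}}(\|P_nu\|_i+\|Q_nu\|_j).$$
Taking limits gives (c). Part (d) follows because $\|h\|_i\le\|h\|+(i-1)b$.

Since $a_i\to0$, (1) gives
$$\operatorname{Lim}|||u|||=\sup_i\big((1-a_i)\operatorname{Lim}[u]+a_i|\varphi_i(h)|\big).$$
This implies (e) and (f). ∎

**Lemma 2.** *Let $\Phi(\xi_1,\dots,\xi_n)$ be a family. For $0\le i\le n$, let $\Phi_i(\xi_1,\dots,\xi_i)$ be its head with respect to the remaining variables. Suppose that $\delta(\Phi_i)\le b_i$ and $\|\Phi_i-\Phi_{i-1}\|\le\omega_i$ everywhere. Put $\omega_{n+1}=0$. Then*
$$\langle\Phi\rangle_m\le m\max_{0\le i\le n}(b_i+\omega_{i+1})+\sum_{i=1}^n\omega_i.$$

*Proof.* Fix $\epsilon>0$ and choose $k_0$ with $\|Q_{k_0}\Phi_0\|<b_0+\epsilon$. With the earlier variables fixed, $\Phi_i-\Phi_{i-1}$ tends to zero coordinatewise in $\xi_i$. We can therefore choose $\xi_1,k_1,\dots,\xi_n,k_n$ successively, with $k_i$ increasing, so that
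$$\|P_{k_{i-1}}(\Phi_i-\Phi_{i-1})\|<\epsilon,\qquad \|Q_{k_i}\Phi_i\|<b_i+\epsilon.$$
We can also place $(\xi_1,\dots,\xi_n)$ in any prescribed member of the product ultrafilter.

Put $k_{n+1}=\infty$. If an interval $E$ starts in $(k_i,k_{i+1}]$ and ends in $(k_j,k_{j+1}]$, then
$$\|E\Phi\|\le b_i+\omega_{i+1}+\sum_{r=i+2}^{j+1}\omega_r+(n+1)\epsilon.$$
A term $\omega_r$ occurs in the last sum only if $E$ contains both $k_{r-1}$ and $k_{r-1}+1$. For each $r$, at most one of a collection of disjoint intervals does so. Summing over $m$ intervals bounds $\operatorname{Lim}\|Q_{k_0}\Phi\|_m$ by the asserted quantity plus $m(n+1)\epsilon$. ∎

## 3. Types and a reduction

Let $C\subset X$ be nonempty, closed, bounded and convex, and let $T:C\to C$ be nonexpansive for $|||\cdot|||$. Diameters and Lipschitz constants refer to this norm.

A *type* is an ultrafilter $p$ on $C$. We write $x\to p$ for a variable running along $p$. Its head is $z_p$, and its tail seminorms are $\langle p\rangle_m$. The type of a $C$-valued family is the image of its ultrafilter. Put
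$$r_p(b)=\lim_{x\to p}|||b-x|||,\qquad c(q,p)=\lim_{y\to q}r_p(y),\qquad D(p)=c(p,p).$$
Since $\delta(z_p)=\delta(z_p-b)$ for $b\in C$, Lemma 1(b) gives
$$\delta(z_p)\le\inf_Cr_p\le D(p).\tag{3}$$

Call $p$ *approximately fixed* (a.f.) if $\lim_{x\to p}|||Tx-x|||=0$. For $\lambda\in\mathbb N$, the contraction principle defines the resolvent $J_\lambda:C\to C$ by
$$J_\lambda b=\lambda^{-1}b+(1-\lambda^{-1})TJ_\lambda b.$$
This equation shows that $J_\lambda$ is nonexpansive and that
$$|||TJ_\lambda b-J_\lambda b|||\le\lambda^{-1}\operatorname{diam}C,\qquad |||J_\lambda b-b|||\le\lambda|||Tb-b|||.$$
Thus a.f. types exist, and every a.f. type $p$ satisfies
$$\lim_{x\to p}|||J_\lambda x-x|||=0,\qquad r_p(J_\lambda b)\le r_p(b),\qquad r_p(Tb)\le r_p(b).\tag{4}$$

**Definition.** A type $p$ with head $z$ is *balanced* if $\delta(z)>0$ and, for $x\to p$ and all $m$:

- **(B1)** $H(Tx)=z$;
- **(B2)** $D(p)\le\delta(z)$;
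- **(B3)** $\langle x\rangle_m\le(m+0.95L\sqrt m)\,\delta(z)$;
- **(B4)** $\langle x-\eta z\rangle_m\le((1-\eta)m+2\Delta)\,\delta(z)$.

These conditions are invariant under *rescaling*, which replaces $C$ by $C/d$ and $T$ by $x\mapsto T(dx)/d$. An *invariant set* will mean a nonempty closed convex $T$-invariant subset of $C$.

**Lemma 3.** *Suppose that $T$ has no fixed point. After passing to an invariant set and rescaling, we have $\operatorname{diam}C\le3$ and $D(p)\ge1$ for every a.f. type $p$. Moreover, there is $K$ such that for every a.f. type $p$ and every $m\le900$,*
$$\langle p\rangle_m\le0.48L\sqrt m\,D(p)\quad\text{or}\quad\sup_{y\in C}\|Q_Ky\|_m\le0.95L\sqrt m\,D(p).\tag{5}$$

*Proof.* If $p$ is a.f. and $r>D(p)$, then $C(p,r)=\{b\in C:r_p(b)\le r\}$ is an invariant set of diameter at most $2r$.

Suppose that the infimum of $D$ over a.f. types were zero on every invariant set. We would obtain nested invariant sets with diameters tending to zero, and hence a fixed point. So we may assume that this infimum is positive on $C$, and rescale it to be $1$. Passing to a set $C(p,3/2)$ gives the first assertion.

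For each $m$, property (5) persists when $C$ shrinks and $K$ grows. It is therefore enough to arrange it for one $m\le900$. If every a.f. type satisfies the first alternative, there is nothing to do. Otherwise let $d\ge1$ be the infimum of $D(p)$ over the a.f. types that violate it. Choose such a type $q$ with $D(q)<r:=1.001d$. By (3), we can choose $K$ with $\gamma_K\ge0.999$ and $\|Q_Kz_q\|\le r$.

For $y\in C(q,r)$, apply Lemma 1(c) to $Q_K(y-x)$, where $x\to q$. This gives
$$\|Q_K(y-z_q)\|_m+\langle q\rangle_m\le g(2m)r/\gamma_K.$$
Consequently
$$\|Q_Ky\|_m\le\big(3.01m+(1.42-0.48)L\sqrt m\big)d\le0.95L\sqrt m\,d.$$
So (5) holds on $C(q,r)$. ∎

## 4. Constructing a balanced type

**Proposition 4.** *In the situation of Lemma 3, there is a balanced type.*

By (2), $\|x-y\|\le\Delta$ for $x,y\in C$. Fix $a\in C$, enlarge $K$ so that $\|Q_Ka\|\le1$, and put
$$s=\frac{1-\gamma_K}{200M\Delta},\qquad t_l=s(1-1/M)^l\quad(l\ge0).$$
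Thus $\sum_lt_l=Ms<1$.

Define a pseudometric on types by
$$\operatorname{dist}(p,q)=\sup\big\{|\lim\nolimits_p\phi-\lim\nolimits_q\phi|:\ \phi:C\to\mathbb R\text{ is 1-Lipschitz}\big\}.$$
It is complete, because a Cauchy sequence converges to any of its cluster points in the compact space of ultrafilters. The a.f. types form a closed set. The maps $p\mapsto z_p$ and $p\mapsto\langle p\rangle_m$ are Lipschitz, the latter with constant $m\Delta/3$. The function $c$ is 1-Lipschitz in each variable.

Let $\lambda$ run along a fixed free ultrafilter on $\mathbb N$. For a type $p$ and $x,y\to p$, define two a.f. types:

- $Ap$ is the type of $J_\lambda((1-s)x+sa)$, with the variables in the order $\lambda,x$;
- $B_tp$ is the type of $J_\lambda((1-t)x+ty)$, with the variables in the order $\lambda,y,x$.

The map $A$ is a $(1-s)$-contraction for dist. So there is an a.f. type $p_0$ with $\operatorname{dist}(Ap_0,p_0)=0$. Put
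$$p_{l+1}=B_{t_l}p_l,\qquad z_l=z_{p_l},\qquad\delta_l=\delta(z_l).$$
By (4) and the convexity of $r_q$, for every a.f. type $q$ we have
$$\operatorname{dist}(p_{l+1},p_l)\le3t_l,\qquad c(p_l,q)\le c(p_0,q)\le\lim_{x\to p_0}r_q((1-s)x+sa).\tag{6}$$

The heads move much more slowly than the types:
$$N(z_{l+1}-z_l)\le3t_l.\tag{7}$$
To see this, fix $\lambda$, let $y,x\to p_l$, and write $t=t_l$, $D=D(p_l)$ and $u=J_\lambda((1-t)x+ty)$. By (4),
$$\operatorname{Lim}|||u-x|||\le tD,\qquad\operatorname{Lim}|||u-y|||\le(1-t)D.$$
Since $x-y$ has head zero, Lemma 1(e) gives $\operatorname{Lim}[x-y]=D$. Hence $\operatorname{Lim}[u-x]\ge tD$. By Lemma 1(f), $N(Hu-z_l)\le tD\le3t$. Taking the limit in $\lambda$ proves (7).

Summing (7) and using (2), we obtain $\|z_l-z_0\|\le\Delta s$.

**Lemma 5.** *If $\langle p_l\rangle_m\le\rho m+2\Delta$ for all $m$, then $D(p_l)\le\rho$.*

*Proof.* Put $c=c(p_0,p_l)$. By (6), $c\ge D(p_l)\ge1$. Suppose that $c>\rho$. Let $x\to p_0$ and $y\to p_l$, in this order, and put
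$$v=(1-s)(x-y)+s(a-y).$$
Then $\|Hv\|\le2\Delta s$, so $N(Hv)<1$. By (6), $\operatorname{Lim}|||v|||\ge c$. Lemma 1(e) therefore gives $\operatorname{Lim}[v]\ge c$.

We contradict this by bounding
$$R_{k,m}=\gamma_k\operatorname{Lim}\|Q_kv\|_m/g(m)$$
by a constant smaller than $c$ in each of four cases. Note that
$$\langle v\rangle_m\le(1-s)g(m)c+s\langle p_l\rangle_m,\qquad\langle p_l\rangle_m\le\Delta m.$$

*Case 1: $k<K$.* Lemma 1(c) gives $R_{k,m}\le\gamma_K(c+3\Delta s)<c$.

*Case 2: $m>900$.* Lemma 1(d) gives
$$\operatorname{Lim}\|v\|_m\le(1-s)g(m)c+s(\rho m+4\Delta).$$
Since $4\Delta\le0.96L\sqrt m$, we get $R_{k,m}\le(1-s)c+s\max(\rho,0.96c)$.

*Case 3: $m\le900$, and $p_l$ satisfies the first alternative in (5).* We have $\langle p_0\rangle_m\le\langle p_l\rangle_m+m\Delta Ms$. Hence
$$\operatorname{Lim}\|v\|_m\le2\Delta sm+\langle p_0\rangle_m+\langle p_l\rangle_m\le0.97g(m)c.$$

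*Case 4: $m\le900$, $k\ge K$, and $p_l$ satisfies the second alternative in (5).* Then $\|Q_k(a-y)\|_m\le0.96g(m)c$. Hence $R_{k,m}\le(1-s)c+0.96sc$.

By Lemma 1(a), $\operatorname{Lim}[v]<c$, a contradiction. ∎

**Lemma 6.** *For $l\ge0$ we have $D(p_l)\le\delta_l+\Lambda t_l$. For $l\ge1$, $\zeta\in\{0,\eta\}$ and $x\to p_l$,*
$$\langle x-\zeta z_l\rangle_m\le\big((1-\zeta)\delta_l+\Lambda t_l\big)m+2\Delta.\tag{8}$$

*Proof.* Put $p_j=p_0$, $\delta_j=\delta_0$ and $t_j=s$ for $j<0$. Fix $l$. We unfold the construction of $p_l$.

For $i\ge1$, let $\theta_i=t_{l-i}$ and
$$S_i(x)=J_{\lambda_i}((1-\theta_i)x+\theta_iy_i).$$
Here $y_i\to p_{l-i}$ if $i\le l$, and $y_i=a$ otherwise. Regard $\xi_i=(\lambda_i,y_i)$ as one variable. The map $\Psi_i=S_1\circ\dots\circ S_i$ has Lipschitz constant at most $\pi_i=\prod_{j\le i}(1-\theta_j)$. Put $\Psi_0=I$ and $\pi_0=1$.

Choose $n\ge l$ with $\pi_n\le t_l$, and consider
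$$\Phi(\xi_1,\dots,\xi_n,x)=\Psi_n(x),\qquad x\to p_0.$$
The type of $S_{i+1}\circ\dots\circ S_n(x)$ is at distance zero from $p_{l-i}$. So $\Phi$ has the same limits of Lipschitz functions as $p_l$. For $i\le n$, the partial head $\Phi_i$ is the head of $\Psi_i(x)$ as $x\to p_{l-i}$.

By (4), $\lim_{x\to p_{l-i}}|||S_ix-x|||\le3\theta_i$. Thus $\Phi_i$ is within $\|\cdot\|$-distance $\Delta\pi_{i-1}\theta_i$ of the head of $\Psi_{i-1}(x)$ as $x\to p_{l-i}$. That head does not depend on $\xi_i$, so $\Phi_{i-1}$ is within the same distance of it. In Lemma 2 we may therefore take
$$\omega_i=2\Delta\pi_{i-1}\theta_i\quad(i\le n),\qquad\omega_{n+1}=2\Delta\pi_n.$$
These numbers sum to $2\Delta$.

Put $h_i=1-\pi_i$. For $0\le i\le n$,
$$\|\Phi_i-z_l\|\le2\Delta h_i,\qquad\delta(\Phi_i)\le\pi_iD(p_{l-i})\le D(p_{l-i})-h_i.\tag{9}$$
The second estimate follows from (3) and $\delta(\Phi_i)=\delta(\Phi_i-\Psi_i(b))\le\pi_ir_{p_{l-i}}(b)$ for $b\in C$. For the last index, $\delta(\Phi-\zeta z_l)=\zeta\delta_l\le(1-\zeta)\delta_l$.

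*The case $l=0$.* All $\omega_i$ are at most $2\Delta s$. Lemmas 2 and 5 give an index $i\le n$ with
$$D(p_0)\le\min\big(\delta_0+2\Delta h_i,\ D(p_0)-h_i\big)+2\Delta s.$$
Hence $h_i\le2\Delta s$, and so $D(p_0)\le\delta_0+\Lambda s$.

*The inductive step.* Let $l\ge1$, and assume the bound on $D(p_j)$ for $j<l$. Fix $i\le n$, and put $h=h_i$ and $\Sigma=\sum_{j\le\min(i,l)}\theta_j$. Since $\Sigma\le1$, we have $h\ge1-e^{-\Sigma}\ge\Sigma/2$. The definition of $t_j$ and (7) give
$$t_{l-i}=t_l+\Sigma/M\le t_l+2h/M,\qquad\delta_{l-i}\le\delta_l+6h/M.$$
Since $\theta_{i+1}\le2t_{l-i}$ and $\pi_n\le t_l$, we also have $\omega_{i+1}\le4\Delta t_l+0.01h$. We claim that
$$\delta(\Phi_i-\zeta z_l)+\omega_{i+1}\le(1-\zeta)\delta_l+\Lambda t_l.\tag{10}$$

If $h\le8\Delta t_l$, the first estimate in (9) bounds the left side by $(1-\zeta)\delta_l+(24\Delta^2+4\Delta)t_l$. This suffices.

If $h>8\Delta t_l$, then $i\ge1$ and $\omega_{i+1}\le0.51h$. The induction hypothesis and (9) give
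$$\delta(\Phi_i)\le\delta_{l-i}+\Lambda t_{l-i}-h\le\delta_l+\Lambda t_l-0.8h.$$
Moreover,
$$\delta(\Phi_i-\zeta z_l)\le(1-\zeta)\delta(\Phi_i)+\zeta\|\Phi_i-z_l\|\le(1-\zeta)\delta(\Phi_i)+0.1h.$$
Again (10) follows.

Lemma 2, applied to $\Phi-\zeta z_l$, now gives (8). Taking $\zeta=0$ and applying Lemma 5 gives the bound on $D(p_l)$. ∎

*Proof of Proposition 4.* By (6), the types $p_l$ converge to an a.f. type $p$, and $z_l\to z=z_p$ in norm. Condition (B1) holds because $p$ is a.f.

Lemma 6 and (3) give $\delta(z)=D(p)\ge1$, and hence (B2). Passing to the limit in (8) gives (B4), and also $\langle p\rangle_m\le m\delta(z)+2\Delta$. The latter implies (B3) for $m>900$. For $m\le900$, either alternative in (5) implies (B3). ∎

## 5. Rigidity

This section does not use the reduction in Lemma 3.

**Proposition 7.** *If there is a balanced type, then $Ta=a$ for every $a\in C$.*

*Proof.* Let $p$ be balanced with head $z$, and fix $a\in C$. Put $w=(z-a)/\delta(z)$. Choose $k_0$ with $\|Q_{k_0}w\|\le2$, and set
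$$\tau_0=\frac{1-\gamma_{k_0}}{2M\|w\|},\qquad\Omega=\Big\{(\alpha,\beta):0<\beta<\tau_0\alpha,\ \alpha<\frac1{4M}\Big\}.$$
These depend only on $w$. Note that $\|w\|\ge1$ and $\tau_0N(w)\le1$. Rescale so that $\delta(z)=1$.

We use four variables $y,x_1,x_2,x_3\to p$, in this order. The symbol $\operatorname{Lim}$ refers to all four, while $\operatorname{Lim}_x$ keeps $y$ fixed. Whenever the coefficients are nonnegative, put
$$W(\alpha,\beta,r,t)=(\alpha-\beta)y+\beta a+(1-\alpha-r-t)x_1+rx_2+tx_3.$$
Let $F_W(y)$ be the head of $TW$ with $y$ fixed. Let $G_W=G(\alpha,\beta,r,t)$ be its head in all four variables. The function $G$ is Lipschitz, and $G(0,0,0,0)=z$ by (B1).

Our main task is to prove that $G(\alpha,\beta,0,0)=z-\beta w$ on $\Omega$.

### Step 0. Moving towards $a$ creates a margin

Let $u$ be a family in these variables with $Hu=0$ and $\operatorname{Lim}[u]\le1$. For $0<\tau\le\tau_0$, put $v=(1-\tau)u+\tau(x_i-a)$. We claim that
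$$\gamma_k\operatorname{Lim}\|Q_kv\|_m\le g(m)-\tau\sqrt m\qquad\text{for all }k,m.\tag{11}$$
We have $Hv=\tau w$, and (B3) gives $\langle v\rangle_j\le j+(L-500\tau)\sqrt j$.

For $k\ge k_0$, Lemma 1(d) applied to $Q_kv$ gives the bound $2\tau+g(m)-500\tau\sqrt m$. For $k<k_0$, Lemma 1(c) gives the bound
$$\gamma_{k_0}(1+\tau\|w\|)g(m)\le(1-\tau)g(m).$$
Both bounds imply (11).

### Step 1. Computing $\delta(F_W)$

For $b\in C$, compare $TW$ with the vectors $T((\alpha-\beta)y+\beta a+(1-\alpha)b)$ and $T(\beta a+(1-\beta)b)$ of $X$. Since $\inf_C r_p\le1$, Lemma 1(b) gives
$$\delta(F_W(y))\le1-\alpha,\qquad\delta(G_W)\le1-\beta.\tag{12}$$

Now let $(\alpha,\beta)\in\Omega$ and $U=W(\alpha,\beta,0,t)$, with $t>0$ small. Here and below, the required smallness of $t$ is locally uniform on $\Omega$. We claim that
$$\lim_y\delta(F_U(y))=1-\alpha.\tag{13}$$

Put $u=x_1-(1-\eta)y-\eta x_3$. Apply Lemma 1(c) with $y$ fixed, and again to the tail with $y,x_1$ fixed. This gives
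$$\operatorname{Lim}\|u\|_m\le\max_{\substack{i+j+k=m+2\\i,j,k\ge1}}\Big((1-\eta)\lim_y\|z-y\|_i+\langle x_1-\eta z\rangle_j+\eta\langle x_3\rangle_k\Big).$$
Since $x_1-y$ has head zero, (B2) gives $\lim_y\|z-y\|_i\le\langle x_1-y\rangle_i\le g(i)$. Together with (B3) and (B4), this yields
$$\operatorname{Lim}\|u\|_m\le(1-\eta)m+3\Delta\sqrt m.$$

With $\alpha'=\alpha-t(1-\eta)/\eta$, we have
$$x_1-U=(\alpha'-\beta)(x_1-y)+\beta(x_1-a)+(t/\eta)u.$$
Take $t$ so small that $\beta\le\tau_0\alpha'$ and $3\Delta t\le\eta\beta$. By (11),
$$\gamma_k\operatorname{Lim}\|Q_k(x_1-U)\|_m\le\alpha'g(m)-\beta\sqrt m+\frac t\eta\big((1-\eta)m+3\Delta\sqrt m\big)\le\alpha g(m).$$
The head of $x_1-U$ is $\beta w$, and $N(\beta w)\le\alpha$. So $\operatorname{Lim}|||x_1-U|||\le\alpha$ by Lemma 1(a) and (e).

By (B1) and nonexpansiveness, $\lim_y\delta(z-F_U(y))\le\alpha$. Together with (12), this proves (13).

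### Step 2. An exact distance bound with $y$ fixed

Call $(\sigma,\tau)$ *admissible* if $0<\tau\le\tau_0\sigma$ and
$$\nu(\sigma,\tau):=M\sup_j\big((1-\varepsilon_j^3)\sigma+\varepsilon_j\tau|f_j(w)|\big)<1.$$
Note that $M\sigma\le\nu(\sigma,\tau)\le M(\sigma+\tau\|w\|)$. For an admissible pair and $i\in\{1,2\}$, let
$$v=(\sigma-\tau)y+\tau a+(1-\sigma)x_i.\tag{14}$$
We claim that
$$\operatorname{Lim}_x|||x_3-v|||\le1\quad\text{for almost all }y.\tag{15}$$

With $y$ fixed, the head of $x_3-v$ is $h_y=(\sigma-\tau)(z-y)+\tau w$. By (11),
$$\lim_y[h_y]\le\operatorname{Lim}[(\sigma-\tau)(x_3-y)+\tau(x_3-a)]\le\sigma.$$
Also $f_j(h_y)\to\tau f_j(w)$ for each $j$. Since $\varepsilon_j\to0$, it follows that $\lim_yN(h_y)\le\nu(\sigma,\tau)$. So for almost all $y$ we have $N(h_y)<1$, and then $\|h_y\|\le1$ by (2).

With $y$ fixed, (B2) and (B3) give $\langle x_3-v\rangle_j\le j+(L-\tau)\sqrt j$. For the values of $y$ just selected, Lemma 1(d) gives
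$$\operatorname{Lim}_x\|x_3-v\|_m\le1+g(m)-\tau\sqrt m\le g(m)\qquad(m\ge\tau^{-2}).$$

Only finitely many $m$ remain. By (B2), the family $x_3-v$ has the form treated in Step 0. The supremum over $k$ commutes with limits, as in the proof of Lemma 1(a). Hence
$$\lim_y\sup_k\gamma_k\operatorname{Lim}_x\|Q_k(x_3-v)\|_m<g(m)$$
for each remaining $m$. Thus $\operatorname{Lim}_x[x_3-v]\le1$ for almost all $y$. Lemma 1(e) now gives (15).

### Step 3. The basic inequality

Let $U$ be as in Step 1, with $t\le1/2$. The pair $(\alpha,\beta)/(1-t)$ is admissible. So $U=(1-t)v_0+tx_3$, where $v_0$ has the form (14). For any $v$ of the form (14), put
$$V=(1-t)v_0+tv=W(\alpha+t\sigma,\beta+t\tau,r,0).$$
Here $r=0$ if $i=1$, and $r=t(1-\sigma)$ if $i=2$. By (15), for almost all $y$,
$$\operatorname{Lim}_x|||TU-TV|||\le t,\qquad\operatorname{Lim}_x|||U-x_3|||\le1-t.$$

Fix $y,x_1,x_2$, and let $h$ be the head of $TU$ in the variable $x_3$. Then $TV$ is a constant vector of $X$. Lemma 1(b) and (B1) give
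$$\lim_{x_3}[TU-TV]\ge\delta(h)\ge1-\delta(h-z)\ge1-\lim_{x_3}|||U-x_3|||.$$
Consequently $\operatorname{Lim}_x[TU-TV]\ge t$ for almost all $y$. For such $y$, Lemma 1(f) gives
$$N(F_U(y)-F_V(y))\le t.$$

On the other hand, (12) and (13) give
$$\lim_y[F_U(y)-F_V(y)]\ge\lim_y\delta(F_U(y)-F_V(y))\ge t\sigma.$$
By the definition of $N$, for every $j$,
$$(1-\varepsilon_j^3)t\sigma+\varepsilon_j|f_j(G_U-G_V)|\le t/M.\tag{16}$$
The smallness required of $t$ does not depend on $(\sigma,\tau)$.

### Step 4. Independence of $\alpha$

Let $(\sigma,\tau)\to(1/M,0)$ through admissible pairs, for instance with $\sigma=1/M-2\tau\|w\|$. In the limit, (16) becomes $|f_j(G_U-G_V)|\le\varepsilon_j^2t/M$. Each functional in our list occurs infinitely often, so $G_U=G_V$ at the limiting parameters. Using both $i=1$ and $i=2$, we obtain
$$G(\alpha,\beta,0,t)=G(\alpha+t/M,\beta,0,0)=G\big(\alpha+t/M,\beta,t(1-1/M),0\big).\tag{17}$$

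Put $\alpha_1=\alpha+t/M$ and $r=t(1-1/M)$. Renaming a variable shows that $G(\alpha_1,\beta,r,0)=G(\alpha_1,\beta,0,r)$. A second use of (17) therefore gives
$$G(\alpha_1,\beta,0,0)=G(\alpha_1+r/M,\beta,0,0).$$
By local uniformity, this holds for every $(\alpha_1,\beta)\in\Omega$ and all small $r>0$.

Since $G$ is Lipschitz, $G(\alpha,\beta,0,0)$ does not depend on $\alpha$ in $\Omega$. Denote it by $\Gamma(\beta)$. The function $\Gamma$ is Lipschitz. Taking $\alpha=2\beta/\tau_0$ shows that $\Gamma(\beta)\to z$ as $\beta\to0$.

### Step 5. Identification of $\Gamma$

Fix a functional $f$ from the list, and take a large $j$ with $f_j=f$. Put
$$\tau=\varepsilon_j,\qquad\sigma=1/M-\varepsilon_j^2|f(w)|-\varepsilon_j^3.$$
This pair is admissible. Indeed,
$$\nu(\sigma,\tau)/M=\sigma+\sup_n\big(\varepsilon_n\varepsilon_j|f_n(w)|-\varepsilon_n^3\sigma\big).$$
For large $j$, the terms with $n<j$ are negative, because $\varepsilon_j=\varepsilon_{j-1}^3$. The term with $n=j$ is at most $\varepsilon_j^2|f(w)|$. The terms with $n>j$ are at most $\varepsilon_j^4\|w\|<\varepsilon_j^3$.

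Apply (16) with $i=1$. For small $t>0$, (17) gives $G_U=\Gamma(\beta)$, while $G_V=\Gamma(\beta+t\tau)$. Thus
$$|f(\Gamma(\beta+t\tau)-\Gamma(\beta))|\le t\tau\big(|f(w)|+2\varepsilon_j\big).$$
Letting $t\to0$ and then $j\to\infty$ shows that $|(f\circ\Gamma)'|\le|f(w)|$ wherever the derivative exists. Hence
$$|f(\Gamma(\beta)-z)|\le\beta|f(w)|.$$

By scaling and approximation, this holds for every finite functional $f$. Therefore $\Gamma(\beta)=z-\kappa\beta w$ for some scalar $\kappa$ with $|\kappa|\le1$. Since $w=z-a$, (12) gives
$$|1-\kappa\beta|=\delta(\Gamma(\beta))\le1-\beta.$$
This forces $\kappa=1$.

### Step 6. Iteration

Fix $(\alpha,\beta)\in\Omega$, and let $p'$ be the type of $W(\alpha,\beta,0,0)$. Its head is
$$z'=z-\beta w=a+(1-\beta)(z-a),$$
so $\delta(z')=1-\beta$. By Step 5, $p'$ satisfies (B1).

We have $W(\alpha,\beta,0,0)=\beta a+(1-\beta)\bar x$, where $\bar x$ is a convex combination of $y$ and $x_1$. Conditions (B2)–(B4) therefore pass to $p'$ by the triangle inequality. So $p'$ is balanced.

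Since $(z'-a)/\delta(z')=w$, we can repeat the construction with the same $(\alpha,\beta)$. After $n$ steps we obtain a balanced type carried by $a+(1-\beta)^n(C-a)$. Along this type, the heads of $x$ and $Tx$ coincide. They are within $(1-\beta)^n\operatorname{diam}C$ of $a$ and $Ta$, respectively. Letting $n\to\infty$ gives $Ta=a$. ∎

## 6. Proofs of the main results

*Proof of the Theorem.* Let $X$ have a basis. Suppose that a $|||\cdot|||$-nonexpansive self-map of a nonempty closed bounded convex subset of $X$ has no fixed point. By Lemma 3 and Proposition 4, a rescaled restriction of the map has a balanced type. By Proposition 7, that restriction is the identity, a contradiction. So $(X,|||\cdot|||)$ has the FPP, and so do its closed subspaces.

By the Banach–Mazur theorem, every separable Banach space embeds isometrically in $C[0,1]$, which has a monotone basis. Making the interval projections contractive costs a factor of at most $2$. By (2), the total distortion is at most $4\Delta/3<10^5$. ∎

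*Proof of the Corollary.* Part 1 is immediate. For part 2 we use a theorem of Davis, Figiel, Johnson and Pełczyński [4]: if $Y^*$ is separable, there is a bounded linear surjection $R:Z\to Y$ from a space $Z$ with a shrinking basis.

Construct $|||\cdot|||$ on $Z^*$ using the dual basis. This norm is coordinatewise lower semicontinuous, and hence weak\* lower semicontinuous. The map $R^*$ is a weak\*-continuous isomorphic embedding. So $y^*\mapsto|||R^*y^*|||$ is an equivalent weak\* lower semicontinuous norm on $Y^*$, and therefore a dual norm. It has the FPP. ∎

The proof uses the large constant $L$. It does not decide whether every norm on a separable space can be approximated by norms with the FPP.
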